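\documentclass[10pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lm}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{state}{Theorem}
\numberwithin{equation}{section}

\def\<{\langle}
\def\>{\rangle}
\def\a{\alpha}
\def\l{\lambda}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\cO{\mathcal O}
\def\cK{\mathcal K}
\def\cA{\mathcal A}
\def\cB{\mathcal B}
\def\cE{\mathcal E}
\def\cJ{\mathcal J}
\def\cP{\mathcal P}
\def\sD{\mathsf D}
\def\sH{\mathsf H}
\def\sM{\mathsf M}
\def\sN{\mathsf N}
\def\Gr{\mathrm{Gr}}
\def\bGr{\mathbf{Gr}}
\def\oU{\overline U}
\def\oB{\overline B{}^\vee}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Sat}{Sat}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Dist}{Dist}
\DeclareMathOperator{\CT}{CT}

\begin{document}
\title[Geometric Satake for Demazure modules]
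{A geometric Satake equivalence for Borel subgroups and Demazure modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We extend the geometric Satake equivalence to Borel and parabolic
subgroups, over the integers and in every characteristic. Demazure
modules are realized on the top cohomology of the varieties in
Ion's weight multiplicity formula.
\end{abstract}
\maketitle

\section*{Introduction}

Let $G$ be a split connected reductive group over $\Z$, with a
maximal torus $T$ and a Borel subgroup $B\supset T$. Let $k$ be a
commutative Noetherian ring of finite global dimension, for instance
$\Z$ or any field. Each weight $\l$ is an extremal weight of exactly
one Weyl module $V_\l$ over $k$, and the $\l$--weight space of $V_\l$
generates a $B_k$--submodule, the Demazure module $D_\l$. For $k=\C$,
Ion \cite{ion} showed that the multiplicity of $\mu$ in $D_\l$ is the
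number of top dimensional components of a subvariety $M_{\l,\mu}$ of
the affine flag variety of the dual group $G^\vee$. He asked whether
this formula reflects an extension of the theory of Mirkovi\'c and
Vilonen \cite{mv} to groups which, like $B$, are not reductive.

In this paper we construct such an extension. Our first result turns
the numerical formula into an isomorphism of $B_k$--modules. The
varieties $M_{\l,\mu}$ and the numbers $n_{\l,\mu}$ are recalled in
Section \ref{varieties}.

\begin{state}\label{thm1}
Let $\l$ be a weight. Each $M_{\l,\mu}$ is empty or of pure dimension
$n_{\l,\mu}$. For every integer $i$ the sum
$$
\bigoplus_\mu H_c^{2n_{\l,\mu}-i}(M_{\l,\mu},k)
$$
is naturally a $B_k$--module, whose weight spaces are the indicated
summands. For $i=0$ this module is $D_\l$. The basis of $D_\l$ given
by the irreducible components of the $M_{\l,\mu}$ is a subset of the
Mirkovi\'c--Vilonen basis of $V_\l$.
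\end{state}

The action comes from an equivalence of categories. Let $\Gr$ be the
affine Grassmannian of $G^\vee$, let $S_\mu\subset\Gr$ be the
semi-infinite orbits, and let $\rho$ be half the sum of the positive
coroots of $G$. A parabolic subgroup $P\supset B$ determines a
parahoric subgroup $I_P$ of the loop group of $G^\vee$. Let $\sD_P$ be
the category of bounded complexes of $k$--sheaves on $\Gr$ which are
constructible along the $I_P$--orbits. Let $\sH_P\subset\sD_P$ consist
of the complexes $\cA$ such that
$$
H^i_c(S_\mu,\cA)=0\quad\text{for all $\mu$ and all }
i\neq2\<\mu,\rho\>.
$$

\begin{state}\label{thm2}
The category $\sH_P$ is the heart of a bounded t--structure on $\sD_P$
and carries a fusion product. The functor
$\cA\mapsto\bigoplus_\mu H_c^{2\<\mu,\rho\>}(S_\mu,\cA)$ lifts to an
equivalence of tensor categories
$$
\sH_P\simeq\Rep(P_k).
$$
The inclusions among the categories $\sH_P$ correspond to restriction
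of representations.
\end{state}

For $P=G$ the category $\sH_G$ consists of the spherical perverse
sheaves, and Theorem \ref{thm2} is the theorem of \cite{mv}, which we
use. The proofs do not use Ion's formula.

Schwer \cite[Theorem 11.7]{schwer} proved a version of Ion's formula
in $\Gr$, and Zhou \cite{zhou} showed that the varieties in that
version are equidimensional. Thus the purity and the count in Theorem
\ref{thm1} are essentially known. The new point is the module
structure, over any $k$. For the Mirkovi\'c--Vilonen basis over $\C$
see \cite{bkk}.

In characteristic zero, the closest result to Theorem \ref{thm2} is
due to Gaitsgory \cite[Proposition 1.5.7]{gaitsgory}. He identifies
the heart of the category of semi-infinite sheaves on $\Gr$ with the
representations of the dual Borel subgroup. This is closely tied to
the equivalence of Arkhipov, Bezrukavnikov and Ginzburg \cite{abg},
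a graded form of which holds in good characteristic \cite{ar},
\cite{mr}. Raskin \cite{raskin} identified semi-infinite sheaves with
Iwahori equivariant ones. Achar, Dhillon and Riche \cite{adr} studied
the semi-infinite t--structure over an arbitrary field and found its
simple objects. They state the analogue of Gaitsgory's equivalence in
positive characteristic as an expectation \cite[\S1.4]{adr}. For
$P=B$, Theorem \ref{thm2} is the constructible form of that
equivalence, with no condition on the characteristic, and also over
$\Z$. Parabolic semi-infinite categories are studied in \cite{dl} and
\cite{rs}.

\section{Preliminaries}\label{prelim}

\subsection{}
We write $X$ for the character lattice of $T$, $\le$ for the dominance
order, and $N$ for the unipotent radical of $B$, whose roots are the
positive ones. For $\l\in X$ let $\l_+$ be the dominant Weyl conjugate
of $\l$, and put
$$
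d_\l=2\<\l_+,\rho\>,\qquad
c_\l=\#\{\a>0\ |\ \<\l,\a^\vee\>>0\}.
$$
The notation $\xi\ll0$ means that $\<\xi,\a^\vee\>$ is sufficiently
negative for all simple $\a$. The objects of $\Rep(G_k)$, $\Rep(B_k)$,
etc.\ are finitely generated over $k$.

Let $G^\vee$ be the complex dual group, with opposite Borel subgroups
$B^\vee=T^\vee U$ and $\oB=T^\vee\oU$. Put $\cO=\C[[x]]$,
$\cK=\C((x))$, $K=G^\vee(\cO)$ and $\Gr=G^\vee(\cK)/K$. For a subgroup
$H\subset G^\vee$ let $H(\cO)_1$ be the kernel of $H(\cO)\to H$. The
Iwahori subgroup $I=I_B$ is the preimage of $\oB$ in $K$. More
generally, $I_P$ is the preimage of the parabolic subgroup containing
$\oB$ whose Levi factor is dual to that of $P$. Our signs follow
\cite{mv}; compared with \cite{ion}, the two Borel subgroups of
$G^\vee$ exchange roles.

\subsection{}\label{orbits}
We write $x^\l$ both for $\l(x)\in T^\vee(\cK)$ and for its image in
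$\Gr$. Consider the orbits
$$
\Gr_\l=Kx^\l,\quad O_\l=Ix^\l,\quad O_\l^-=\oU(\cO)x^\l,\quad
S_\mu=U(\cK)x^\mu,\quad S_\mu^-=\oU(\cK)x^\mu.
$$
The following facts are in \cite[\S\S2, 3]{mv}. The orbit $\Gr_\l$ is
smooth of dimension $d_\l$, and its closure is the union of the
$\Gr_\nu$ with $\nu_+\le\l_+$. There is a $K$--equivariant affine
bundle $p$ from $\Gr_\l$ to the partial flag variety $G^\vee x^\l$. The
orbit $O_\l=p^{-1}(\oU x^\l)$ has codimension $c_\l$ in $\Gr_\l$. The
orbits $S_\mu$ and $S_\mu^-$ are the attracting and repelling sets of
$x^\mu$ for a regular dominant cocharacter of $T^\vee$. We have
$\overline{S_\mu}=\bigcup_{\nu\le\mu}S_\nu$ and
$\overline{S_\mu}\cap S_\mu^-=\{x^\mu\}$. Finally, $S_\mu\cap\Gr_\l$ is
empty or of pure dimension $\<\l_++\mu,\rho\>$.

The affine root subgroups $U_{\beta,n}\subset I$ with
$n<\<\l,\beta\>$ give $T^\vee$--equivariant coordinates on the affine
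space $O_\l$. Those with $\beta>0$ generate a unipotent group
$U_\l\subset U(\cO)_1$, and the action map gives
\begin{equation}\label{product}
U_\l\times O_\l^-\xrightarrow{\ \sim\ }O_\l,\qquad
\dim U_\l=\<\l_++\l,\rho\>-c_\l.
\end{equation}
For antidominant $\l$ the orbit $O_\l=O_\l^-$ is open in $\Gr_\l$. Also,
\begin{equation}\label{repel}
S_\l^-\cap\overline{\Gr_\nu}=\emptyset\ \text{ unless }\l_+\le\nu_+,
\qquad S_\l^-\cap\overline{\Gr_\l}=O_\l^-.
\end{equation}
Indeed, a closed $T^\vee$--stable set meeting $S^-_\l$ contains $x^\l$.
The equivariance of $p$ gives $S_\l^-\cap\Gr_\l\subset O_\l$, and the
repelling set of $x^\l$ in $O_\l$ is $O_\l^-$ by (\ref{product}).

\subsection{}
All complexes are bounded and constructible, for the classical
topology, and have finite dimensional support. All sheaf functors are
derived. We call a complex {\sl equivariant} if it comes from the
equivariant derived category. Let $\sM$ be the triangulated category
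generated by the $T^\vee$--equivariant complexes on $\Gr$; it contains
$\sD_B$. For $\cA\in\sM$, Braden's theorem \cite[Theorem 1]{braden}
gives the natural isomorphism in
\begin{equation}\label{braden}
F_\mu\cA:=R\Gamma_c(S_\mu,\cA)[2\<\mu,\rho\>]\cong
R\Gamma_{S_\mu^-}(\Gr,\cA)[2\<\mu,\rho\>].
\end{equation}
Put $F=\bigoplus_\mu F_\mu$. The {\sl weights} of $\cA$ are the finitely
many $\mu$ with $F_\mu\cA\ne0$. An {\sl $F$--isomorphism} is a morphism
which $F$ sends to an isomorphism.

Let $j:\Gr_\l\to\Gr$ and $j_\l:O_\l\to\Gr$ be the inclusions, and put
$\cJ_\l={}^pH^0(j_!k[d_\l])$. We use the following results of
\cite[\S\S3, 6, 9--13]{mv}.

\begin{Thm}\label{mvthm}
{\rm(a)} On $K$--equivariant perverse sheaves $F$ is concentrated in
degree zero. It gives a tensor equivalence with $\Rep(G_k)$, under
which $F_\mu$ is the $\mu$--weight space. We denote the inverse by
$\Sat$.

{\rm(b)} We have $\cJ_\l=\Sat(V_\l)$, and the map
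$j_!k[d_\l]\to\cJ_\l$ identifies $F_\mu\cJ_\l$ with
$H_c^{2\<\l_++\mu,\rho\>}(S_\mu\cap\Gr_\l,k)$.

{\rm(c)} Every object of $\Rep(G_k)$ is a quotient of one that is free
over $k$.
\end{Thm}

The top compactly supported cohomology of a variety has a basis dual
to the fundamental classes of its top dimensional components. By the
Mirkovi\'c--Vilonen basis of $V_\l$ we mean the one obtained in this
way from (b).

\section{Demazure modules}\label{demazure}

\subsection{}
Our reference for this section is \cite{jantzen}. The Weyl module
$V_\l$ is obtained by base change from the lattice generated under
$\Dist(G)$ by a highest weight vector of weight $\l_+$. Its
$\l$--weight space is free of rank one, and we fix a generator $v_\l$.
Then $D_\l=\Dist(N_k)v_\l$. If $\l$ is antidominant, $D_\l=V_\l$. We
write $k_\xi$ for $k$ with $B_k$ acting through the character $\xi$.

\begin{Lm}\label{universal}
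Let $M\in\Rep(B_k)$ and $\mu\in X$. If $\xi\ll0$, then for every
$m\in M_\mu$ there is a unique $B_k$--linear map
$V_{\mu+\xi}\otimes k_{-\xi}\to M$ sending $v_{\mu+\xi}$ to $m$.
\end{Lm}
\begin{proof}
Put $\l=\mu+\xi$. Choose $h$ so that the homogeneous elements of
$\Dist(N_k)$ of height greater than $h$ kill $M$. Over $\mathbb Q$, the
annihilator of $v_\l$ in the enveloping algebra of $N$ is generated as
a left ideal by the elements $e_\a^{1-\<\l,\a^\vee\>}$, with $\a$
simple. So for $\xi\ll0$ the surjection $u\mapsto uv_\l$ from
$\Dist(N)$ onto the integral Weyl module is bijective in heights at
most $h$. This remains true over $k$. Hence $uv_\l\mapsto um$ is well
defined. It commutes with $T_k$ and $\Dist(N_k)$, and therefore with
$B_k$.
\end{proof}

For antidominant $\xi$, the induced module
$H_\xi=\Ind_{B_k}^{G_k}k_\xi$ is free of finite rank and has lowest
weight $\xi$. The evaluation map ${\rm ev}:H_\xi\to k_\xi$ is bijective
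on that weight space. If $V,V'\in\Rep(G_k)$ and $V$ is free, Frobenius
reciprocity and the tensor identity show that composition with
${\rm ev}\otimes1$ is a bijection
\begin{equation}\label{frobenius}
\Hom_{G_k}(V',H_\xi\otimes V)\cong\Hom_{B_k}(V',k_\xi\otimes V).
\end{equation}

\subsection{}
Let $P\supset B$ be parabolic, with Levi factor $L\supset T$.

\begin{Lm}\label{parabolic}
{\rm(a)} Restriction identifies $\Rep(P_k)$ with a full subcategory of
$\Rep(B_k)$ stable under kernels, cokernels and extensions.

{\rm(b)} Every object of $\Rep(P_k)$ has a finite filtration whose
subquotients are inflated from $L_k$.

{\rm(c)} Every object of $\Rep(L_k)$ is a subquotient of the
restriction of an object of $\Rep(G_k)$.
\end{Lm}
\begin{proof}
By Kempf's theorem, the structure sheaf of $P/B$ has cohomology $\Z$,
in degree zero. So every $P_k$--module $M$ satisfies
$\Ind_{B_k}^{P_k}M=M$ and $R^1\Ind_{B_k}^{P_k}M=0$. The first equality
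gives full faithfulness, hence stability under kernels and cokernels.
If a $B_k$--module $E$ is an extension of two $P_k$--modules, the five
lemma shows that $\Ind_{B_k}^{P_k}E\to E$ is bijective. This proves
(a).

For (b), filter by the weights of a central cocharacter of $L$ which
is positive on the unipotent radical of $P$. For (c), the coaction
embeds $M$ in $M\otimes k[L]$, which is a quotient of $M\otimes k[G]$.
Lifts of finitely many generators of $M$ lie in a $G_k$--submodule of
$M\otimes k[G]$ which is finitely generated over $k$.
\end{proof}

\section{Iwahori constructible complexes}\label{complexes}

\subsection{}
We first show that $\sD_B$ is a quotient of $\sM$. This is a finite
dimensional counterpart of the equivalence in \cite{raskin}. It allows
us to use operations which do not preserve $\sD_B$.

\begin{Lm}\label{conservative}
If $\cA\in\sD_B$ and $F\cA=0$, then $\cA=0$.
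\end{Lm}
\begin{proof}
Suppose $\cA\ne0$. Choose an orbit $O_\l$ which is open in the support
of $\cA$, with $\l_+$ maximal among all orbits in the support. On
$O_\l$ the complex $\cA$ is constant, with stalk $M\neq0$. By
(\ref{repel}), $S_\l^-$ meets the support in the linear subspace
$O_\l^-$ of $O_\l$. By (\ref{braden}), $F_\l\cA$ is a shift of $M$.
\end{proof}

Let $H\subset I$ be a closed pro-unipotent subgroup normalized by
$T^\vee$. A complex $\cA\in\sM$ is supported on a $K$--stable
projective variety $Z$, on which $H$ acts through a unipotent
algebraic group $H'$. Let $a$ and ${\rm pr}$ be the action and the
projection $H'\times Z\to Z$. The averaging functors
$$
\Av_*^H\cA=a_*{\rm pr}^*\cA,\qquad \Av_!^H\cA=a_!{\rm pr}^!\cA
$$
do not depend on the choices and preserve $\sM$. The unit of $H'$
gives natural maps $\Av_*^H\cA\to\cA\to\Av_!^H\cA$, which are
isomorphisms if $\cA$ is $H$--equivariant.

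Suppose that $J'\subset J$ are closed subgroups of $K$ and that
multiplication $H\times J'\to J$ is an isomorphism. Then
$H\times Z=J\times^{J'}Z$. Consequently, both functors send
$J'$--equivariant complexes to $J$--equivariant ones.

\begin{Lm}\label{average}
If $H\subset B^\vee(\cO)$, then $\cA\to\Av_!^H\cA$ is an
$F$--isomorphism. If $H\subset\oB(\cO)$, then $\Av_*^H\cA\to\cA$ is an
$F$--isomorphism.
\end{Lm}
\begin{proof}
In the first case $H$ preserves $S_\mu$, so base change gives
$$
R\Gamma_c(S_\mu,\Av_!^H\cA)=R\Gamma_c(H',\omega_{H'})\otimes
R\Gamma_c(S_\mu,\cA).
$$
The unit identifies the first factor with $k$, since $H'$ is an affine
space. In the second case $H$ preserves $S_\mu^-$. We argue in the same
way with the right hand side of (\ref{braden}) and $R\Gamma(H',k)=k$.
\end{proof}

Let $\sN\subset\sM$ be the kernel of $F$, and let $\sD=\sM/\sN$ be the
Verdier quotient.

\begin{Prop}\label{quotient}
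The functor $\sD_B\to\sD$ is an equivalence.
\end{Prop}
\begin{proof}
Put $H_0=T^\vee(\cO)_1\oU(\cO)$ and
$\Pi=\Av_!^{U(\cO)_1}\Av_*^{H_0}$. We have $\oB(\cO)=H_0\cdot T^\vee$
and $I=U(\cO)_1\cdot\oB(\cO)$. Hence $\Pi$ sends $T^\vee$--equivariant
complexes to $I$--equivariant ones, and so maps $\sM$ to $\sD_B$. By
Lemma \ref{average} the natural maps
$$
\cA\longleftarrow\Av_*^{H_0}\cA\longrightarrow\Pi\cA
$$
are $F$--isomorphisms. By Lemma \ref{conservative}, $\Pi$ kills $\sN$
and so descends to $\sD$. The two maps are invertible in $\sD$. They
are invertible in $\sM$ if $\cA\in\sD_B$, because $\sD_B$ is generated
by $I$--equivariant complexes. Thus $\Pi$ is a quasi-inverse.
\end{proof}

From now on we identify $\sD_B$ with $\sD$.

\subsection{}
For $\xi\in X$, translation by $x^\xi$ defines the {\sl twist}
$$
\cA\<\xi\>=(x^\xi)_*\cA\,[-2\<\xi,\rho\>],\qquad
F_{\mu+\xi}(\cA\<\xi\>)=F_\mu\cA.
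$$
This gives an action of $X$ on $\sD$. For a complex of $k$--modules
$M$, let $W_\mu(M)$ be the skyscraper at $x^\mu$ with stalk
$M[-2\<\mu,\rho\>]$. Then $F_\mu W_\mu(M)=M$, there are no other
weights, and $W_\mu(M)\<\xi\>=W_{\mu+\xi}(M)$. These objects play the
role of the Wakimoto sheaves of \cite{adr}.

\begin{Lm}\label{filtration}
If $\mu$ is a minimal weight of $\cA\in\sD$, there is a morphism
$\cA\to W_\mu(F_\mu\cA)$ inducing the identity on $F_\mu$. Hence $\cA$
is an iterated extension of the objects $W_\nu(F_\nu\cA)$.
\end{Lm}
\begin{proof}
Let $\cA''$ be the restriction of $\cA$ to $\overline{S_\mu}$, extended
by zero. The map $\cA\to\cA''$ is an isomorphism on $F_\mu$, and $\mu$
is the only weight of $\cA''$. Let $i$ be the inclusion of $x^\mu$.
Since $\overline{S_\mu}\cap S_\mu^-=\{x^\mu\}$, formula (\ref{braden})
shows that $i_*i^!\cA''\to\cA''$ is an $F$--isomorphism. So
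$\cA''\cong W_\mu(F_\mu\cA)$ in $\sD$. The last assertion follows by
induction on the number of weights.
\end{proof}

Let $\nu$ be antidominant. Then $O_\nu\subset S_\nu^-$ and
$d_\nu=-2\<\nu,\rho\>$. By (\ref{braden}) and base change, restriction
to $x^\nu$ is an $F$--isomorphism $j_{\nu*}M[d_\nu]\to W_\nu(M)$.
Proposition \ref{quotient} now gives
\begin{equation}\label{stalk}
\Hom_\sD(\cA,W_\nu(M))=\Hom(j_\nu^*\cA,M[d_\nu])
\qquad\text{for }\cA\in\sD_B.
\end{equation}

\begin{Lm}\label{projective}
Let $\l$ and $\nu$ be antidominant, let $M$ be a $k$--module, and let
$i\le1$. Then $\Hom(\cJ_\l,W_\nu(M)[i])=0$ unless $\nu=\l$ and $i=0$.
In that case $f\mapsto F(f)v_\l$ identifies this group with $M$.
\end{Lm}
\begin{proof}
There is a triangle $\cE\to j_!k[d_\l]\to\cJ_\l$ with $\cE$ in perverse
degrees at most $-1$. If $\nu\neq\l$, then $O_\nu$ does not meet
$\Gr_\l$. So $j_\nu^*\cJ_\l=j_\nu^*\cE[1]$ lives in degrees at most
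$-d_\nu-2$, and (\ref{stalk}) gives the vanishing. If $\nu=\l$, then
(\ref{stalk}) identifies the group with $H^i(O_\l,M)$. By
(\ref{braden}) and (\ref{repel}), $F_\l$ is computed on both complexes
by taking cohomology on $O_\l$. This gives the last assertion.
\end{proof}

Over a field, the next two statements have semi-infinite counterparts
in \cite{adr}.

\begin{Lm}\label{orthogonal}
Let $M$ and $M'$ be $k$--modules. Then
$\Hom(W_\mu(M),W_\nu(M')[i])=0$ if $i<0$, and also if $i=0$ and
$\mu\neq\nu$.
\end{Lm}
\begin{proof}
Using a finite projective resolution of $M$, we reduce to $M=k$. The
statement is invariant under twists, so we may assume that $\mu$ and
$\nu$ are antidominant. Then $W_\mu(k)\cong j_{\mu*}k[d_\mu]$. By
(\ref{stalk}), the group is $H^i(O_\mu,M')$ if $\nu=\mu$. It vanishes
for all $i$ unless $O_\nu\subset\overline{\Gr_\mu}$, that is, unless
$\nu\ge\mu$.

For $\nu>\mu$ we use induction on the height of $\nu-\mu$. Lemma
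\ref{filtration} gives a triangle $\cA'\to\cJ_\mu\to W_\mu(k)$, in which
$\cA'$ is an iterated extension of objects $W_{\mu'}(k)$ with
$\mu'>\mu$. Let $i\le0$. In the exact sequence
\begin{multline*}
\Hom(\cA',W_\nu(M')[i-1])\to\Hom(W_\mu(k),W_\nu(M')[i])\\
\to\Hom(\cJ_\mu,W_\nu(M')[i])
\end{multline*}
the first term vanishes by induction and the cases already treated.
The last term vanishes by Lemma \ref{projective}.
\end{proof}

\subsection{}
Let $\sD^{\le n}$, respectively $\sD^{\ge n}$, consist of the $\cA$ for
which $F\cA$ has cohomology in degrees at most $n$, respectively at
least $n$.

\begin{Prop}\label{tstructure}
These subcategories form a bounded t--structure on $\sD$. Its heart is
$\sH_B$, and $F$ is exact and faithful on $\sH_B$.
\end{Prop}
\begin{proof}
By Lemmas \ref{filtration} and \ref{orthogonal}, $\Hom(\cA,\cB)=0$ for
$\cA\in\sD^{\le0}$ and $\cB\in\sD^{\ge1}$. The same holds for
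$\cB\in\sD^{\ge0}$ if $\cA$ and $\cB$ have no common weight.

We construct truncations by induction on the number of weights. For
$W_\mu(M)$, truncate $M$. In general there is a triangle
$\cA'\to\cA\to\cA''$ in which $\cA'$ and $\cA''$ have fewer weights than
$\cA$ and none in common. Then $\cA$ is a successive extension of
$$
\tau_{\le0}\cA',\quad\tau_{\ge1}\cA',\quad
\tau_{\le0}\cA'',\quad\tau_{\ge1}\cA''.
$$
Truncation creates no new weights, so
$\Hom(\tau_{\le0}\cA'',\tau_{\ge1}\cA'[1])=0$. The extension of the two
middle terms therefore splits. By associativity of extensions
\cite[1.3.10]{bbd} we can exchange them, and this gives the required
triangle for $\cA$. Finally, $F$ is exact on the heart and kills no
nonzero object, so it is faithful.
\end{proof}

We write $H^i$ for the cohomology functors of this t--structure. Put
$\cP_{\mu,\xi}=\cJ_{\mu+\xi}\<-\xi\>$.

\begin{Cor}\label{represent}
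Let $\cA\in\sH_B$ and $\mu\in X$. If $\xi\ll0$, the map
$$
\Hom(\cP_{\mu,\xi},\cA)\to F_\mu\cA,\qquad f\mapsto F(f)v_{\mu+\xi}
$$
is bijective. In particular, for $\xi\ll0$ the object $\cA$ is a
quotient of a finite sum of objects $\cP_{\mu,\xi}$, with $\mu$ among
the weights of $\cA$.
\end{Cor}
\begin{proof}
Take $\xi$ such that $\mu+\xi$ and all weights of $\cA\<\xi\>$ are
antidominant, and filter $\cA\<\xi\>$ by Lemma \ref{filtration}. By
Lemma \ref{projective}, the group $\Hom(\cJ_{\mu+\xi},\cdot\,[i])$
vanishes on all steps of the filtration for $i=\pm1$, and the assertion
holds for the subquotients. The five lemma completes the proof.
\end{proof}

\subsection{}\label{fusion}
We now adapt the fusion product of \cite[\S\S5, 6]{mv}. Let
$\bGr\to\mathbb A^1$ be the Beilinson--Drinfeld Grassmannian. Its fiber
over $z$ classifies $G^\vee$--bundles on the line trivialized away from
$\{0,z\}$. We have inclusions
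$$
\Gr\xrightarrow{\ \iota\ }\bGr\xleftarrow{\ \jmath\ }
\Gr\times\Gr\times\C^\times
$$
of the parts over $0$ and over $\C^\times$, and we use the same letters
on the base.

The attracting set $\mathbf S_\nu\subset\bGr$ has fiber $S_\nu$ over
$0$, and fiber $\coprod_{\nu_1+\nu_2=\nu}S_{\nu_1}\times S_{\nu_2}$ over
$z\neq0$. For a complex on $\bGr$, let $h_\nu$ denote the
$!$--pushforward to $\mathbb A^1$ of its restriction to
$\mathbf S_\nu$, shifted by $2\<\nu,\rho\>$. The functor $h_\nu$
commutes with restriction to fibers. On the category generated by the
$T^\vee$--equivariant complexes, Braden's theorem also expresses it as
the $*$--pushforward of the $!$--restriction to the repelling set.
There it commutes with $\iota^!$, and hence with $\jmath_*$.

Let $\sM^{(2)}$, $\sD^{(2)}$ and $\sH^{(2)}$ be the analogues of $\sM$,
$\sD$ and $\sH_B$ for $G\times G$. For $\cE\in\sM^{(2)}$ put
$\Phi\cE=\iota^*\jmath_*(\cE\boxtimes k)\in\sM$. The preceding remarks
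give
\begin{equation}\label{phi}
F_\nu\Phi\cE\cong R\Gamma(\C^\times,k)\otimes
\bigoplus_{\nu_1+\nu_2=\nu}F_{(\nu_1,\nu_2)}\cE.
\end{equation}
So $\Phi$ descends to a functor $\sD^{(2)}\to\sD$, and
$F(H^0\Phi\cE)=F\cE$ for $\cE\in\sH^{(2)}$. By the K\"unneth formula,
$\boxtimes$ descends to a functor $\sD\times\sD\to\sD^{(2)}$. We define
the {\sl fusion product} on $\sH_B$ by
$$
\cA\star\cB=H^0\,\Phi\,H^0(\cA\boxtimes\cB).
$$
It comes with a natural isomorphism
$\kappa:F\cA\otimes_kF\cB\to F(\cA\star\cB)$.

\begin{Lm}\label{compare}
Let $V,V'\in\Rep(G_k)$ be free over $k$, and let $\xi\in X$. There are
isomorphisms
$$
\Sat(V'\otimes V)\cong\Sat(V')\star\Sat(V),\qquad
\Sat(V)\<\xi\>\cong W_\xi(k)\star\Sat(V)
$$
which $F$ sends to $\kappa$.
\end{Lm}
\begin{proof}
Let $\cE$ be $\Sat(V')\boxtimes\Sat(V)$ or $W_\xi(k)\boxtimes\Sat(V)$;
in both cases $F\cE$ lies in degree zero. Suppose that $\cE\boxtimes k$
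extends to a $T^\vee$--equivariant complex $\widetilde\cE$ on $\bGr$
such that all $h_\nu\widetilde\cE$ are constant sheaves. Adjunction
gives a map $\iota^*\widetilde\cE\to\Phi\cE$. By (\ref{phi}) it
identifies $\iota^*\widetilde\cE$ with $H^0\Phi\cE$. On $F_\nu$ it
induces parallel transport in $h_\nu\widetilde\cE$ from $0$ to a point
$z\ne0$.

In the first case take for $\widetilde\cE$ the global convolution of
\cite[\S5]{mv}. Its fiber at $0$ is the convolution product and the
sheaves $h_\nu\widetilde\cE$ are constant. The tensor structure in
Theorem \ref{mvthm}(a) is given by this parallel transport
\cite[Lemma 6.1, Proposition 6.4]{mv}.

In the second case define $e:\Gr\times\mathbb A^1\to\bGr$ as follows.
Regard $(g,z)$ as a bundle trivialized away from $z$, and multiply the
trivialization by $x^\xi$, where $x$ is the coordinate on the line.
Then $e(g,0)=x^\xi g$. For $z\ne0$ we have $e(g,z)=(x^\xi,t_zg,z)$,
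where $t_z=(x+z)^\xi\in T^\vee(\cO)$. Put
$$
\widetilde\cE=e_*(\Sat(V)\boxtimes k)[-2\<\xi,\rho\>].
$$
Its fiber at $0$ is $\Sat(V)\<\xi\>$, and the
$T^\vee(\cO)$--equivariance of $\Sat(V)$ identifies
$\jmath^*\widetilde\cE$ with $\cE\boxtimes k$. Since
$e^{-1}(\mathbf S_{\nu+\xi})=S_\nu\times\mathbb A^1$, the sheaf
$h_{\nu+\xi}\widetilde\cE$ is constant with stalk $V_\nu^{\rm wt}$, the
$\nu$--weight space of $V$. Parallel transport is the action of $t_z$
on $F_\nu\Sat(V)$, which is trivial because $T^\vee(\cO)$ is connected.

The signs caused by shifts depend only on the parities of the numbers
$2\<\nu,\rho\>$. These are constant on the connected components of
$\Gr$, so the signs can be absorbed into the isomorphisms.
\end{proof}

\begin{Cor}\label{lift}
Let $V,V'\in\Rep(G_k)$ with $V$ free, and let $\xi$ be antidominant.
Every $B_k$--linear map $V'\to k_\xi\otimes V$ is the image under $F$
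of a morphism $\Sat(V')\to\Sat(V)\<\xi\>$.
\end{Cor}
\begin{proof}
Lemma \ref{filtration} gives a morphism $\Sat(H_\xi)\to W_\xi(k)$
inducing ${\rm ev}$. Apply $\star\,\Sat(V)$ and Lemma \ref{compare}. We
obtain a morphism $\Sat(H_\xi\otimes V)\to\Sat(V)\<\xi\>$ inducing
${\rm ev}\otimes1$. Now use (\ref{frobenius}).
\end{proof}

\section{The equivalence}\label{equivalence}

\subsection{}
A {\sl test object} is a finite direct sum
$\cE=\bigoplus_r\Sat(V^r)\<\eta_r\>$, where each $V^r\in\Rep(G_k)$ is
free over $k$. We regard $F\cE=\bigoplus_rk_{\eta_r}\otimes V^r$ as a
$B_k$--module. The $\cP_{\mu,\xi}$ are test objects. By Corollary
\ref{represent}, every object of $\sH_B$ is a quotient of a test
object. By Lemma \ref{universal}, every object of $\Rep(B_k)$ is a
quotient of some $F\cE$.

\begin{Lm}\label{linear}
If $f:\cE\to\cE'$ is a morphism of test objects, then $F(f)$ is
$B_k$--linear.
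\end{Lm}
\begin{proof}
We may assume that $\cE'=\Sat(V)\<\eta\>$. Suppose first that
$\cE=\cP_{\mu,\xi}$ with $\xi\ll0$, relative to $\mu$ and $\cE'$. By
Lemma \ref{universal} there is a $B_k$--linear map
$\varphi:V_{\mu+\xi}\to k_{\eta+\xi}\otimes V$ which agrees with $F(f)$
on $v_{\mu+\xi}$. As $\eta+\xi$ is antidominant, Corollary \ref{lift}
gives $\varphi=F(g)$ for some $g:\cP_{\mu,\xi}\to\cE'$. By Corollary
\ref{represent}, $f=g$.

In general choose an epimorphism $\pi$ onto $\cE$ from a finite sum of
objects $\cP_{\mu,\xi}$, with $\xi\ll0$ relative to both $\cE$ and
$\cE'$. By the first case $F(\pi)$ and $F(f\pi)$ are $B_k$--linear.
Since $F(\pi)$ is surjective, so is $F(f)$ $B_k$--linear.
\end{proof}

\begin{Thm}\label{borel}
The functor $F$ lifts to an equivalence $\sH_B\to\Rep(B_k)$. It sends
$\Sat(V)$ to the restriction of $V$, and the twist $\<\xi\>$ to tensor
product with $k_\xi$.
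\end{Thm}
\begin{proof}
For $\cA\in\sH_B$ choose a presentation $\cE_1\to\cE_0\to\cA\to0$ by
test objects. By Lemma \ref{linear}, $F\cA$ becomes a quotient
$B_k$--module of $F\cE_0$. We claim that every morphism $g:\cE\to\cA$
from a test object induces a $B_k$--linear map. Choose a test object
$\cE'$ mapping onto $\cE\times_\cA\cE_0$. The surjection
$F\cE'\to F\cE$ is $B_k$--linear, and so is the composite
$F\cE'\to F\cE_0\to F\cA$. The claim follows.

Thus the action does not depend on the presentation, and all morphisms
of $\sH_B$ induce $B_k$--linear maps. The statement about twists is
clear. The one about $\Sat(V)$ follows from Theorem \ref{mvthm}(c).

The lifted functor is exact and faithful. To see that it is full, let
$\varphi:F\cA\to F\cB$ be $B_k$--linear. Choose an epimorphism
$\pi:\cP\to\cA$, where $\cP$ is a finite sum of objects $\cP_{\mu,\xi}$
with $\xi\ll0$ relative to both $\cA$ and $\cB$. By Corollary
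\ref{represent} there is $g:\cP\to\cB$ such that $F(g)$ and
$\varphi F(\pi)$ agree on the vectors $v_{\mu+\xi}$. These vectors
generate the $B_k$--module $F\cP$, so $F(g)=\varphi F(\pi)$. Then $g$
vanishes on $\ker\pi$ and descends to a morphism inducing $\varphi$.

Finally, every object of $\Rep(B_k)$ is the cokernel of a map
$F\cE_1\to F\cE_0$ for some test objects. By fullness and exactness it
lies in the essential image.
\end{proof}

\begin{Prop}\label{tensor}
The isomorphism $\kappa:F\cA\otimes F\cB\to F(\cA\star\cB)$ is
$B_k$--linear.
\end{Prop}
\begin{proof}
If $\cA$ and $\cB$ are of the form $\Sat(V)$ with $V$ free, this is
Lemma \ref{compare}. For dominant $\zeta$, the vector $v_\zeta$ gives an
embedding of $B_k$--modules $k_\zeta\otimes V\to V_\zeta\otimes V$, which
is split over $k$. By Theorem \ref{borel} it comes from a morphism in
$\sH_B$. Tensor products of split injections are injective, so the
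naturality of $\kappa$ proves the assertion for objects of the form
$\Sat(V)\<\zeta\>$. Every object of $\sH_B$ is a quotient of one of
these, by Corollary \ref{represent}. A second use of naturality
finishes the proof.
\end{proof}

It follows that $\star$ has unique associativity, commutativity and
unit constraints which $F$ sends to the usual ones. With these,
Theorem \ref{thm2} is proved for $P=B$.

\subsection{Proof of Theorem \ref{thm2}}
Let $P$ have Levi factor $L\supset T$. Let $L^\vee\subset G^\vee$ be the
dual Levi subgroup, and let $U_P\subset U$ and $\oU_P\subset\oU$ be the
corresponding unipotent radicals. We write $\Gr^L\subset\Gr$, $F^L$ and
$\rho_L$ for the objects attached to $L$.

The components $\Gr^L_\theta$ of $\Gr^L$ are indexed by the cosets
$\theta$ of the root lattice of $L$ in $X$. Fix a dominant cocharacter
of $T^\vee$ with centralizer $L^\vee$. The attracting set of
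$\Gr^L_\theta$ is $S_\theta=\bigcup_{\mu\in\theta}S_\mu$; let
$q:S_\theta\to\Gr^L_\theta$ be the limit map. Put
$r_\theta=2\<\theta,\rho-\rho_L\>$. For $\cA\in\sM$ and for a complex
$\cB$ on $\Gr^L_\theta$ define
$$
\CT_\theta\cA=q_!(\cA|_{S_\theta})[r_\theta],\qquad
W_P(\cB)=\cB[-r_\theta],
$$
the latter regarded as a complex on $\Gr$. Then $FW_P=F^L$, and
$F^L_\mu\CT_\theta=F_\mu$ for $\mu\in\theta$. Moreover,
$\bigoplus_\theta\CT_\theta$ preserves spherical perverse sheaves, and
under Theorem \ref{mvthm} it is restriction from $G_k$ to $L_k$
\cite[\S15]{br}.

The complex $\cA$ is an iterated extension of the complexes
$\cA|_{S_\theta}$, extended by zero. By the contraction lemma
\cite{braden}, the natural map from the $!$--restriction of
$\cA|_{S_\theta}$ to $\Gr^L_\theta$ to $q_!(\cA|_{S_\theta})$ is an
isomorphism. We obtain an $F$--isomorphism from $W_P(\CT_\theta\cA)$ to
the extension by zero of $\cA|_{S_\theta}$. Thus in $\sD$
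\begin{equation}\label{levi}
\cA\text{ is an iterated extension of the objects }
W_P(\CT_\theta\cA).
\end{equation}

Let $\sD'\subset\sD$ be the triangulated subcategory generated by the
$W_P(\cB)$, with $\cB$ an $L^\vee(\cO)$--equivariant perverse sheaf. We
first show that $\sD'=\sD_P$. The $I_P$--orbits are affine bundles over
partial flag varieties of $L^\vee$, so they are simply connected and
$\sD_P$ is generated by $I_P$--equivariant complexes. For such a complex
$\CT_\theta\cA$ is $L^\vee(\cO)$--equivariant. So (\ref{levi}) gives
$\sD_P\subset\sD'$. Conversely,
$I_P=U_P(\cO)_1\cdot\oU_P(\cO)\cdot L^\vee(\cO)$. Therefore
$$
\Av_!^{U_P(\cO)_1}\Av_*^{\oU_P(\cO)}W_P(\cB)
$$
is $I_P$--equivariant. By Lemma \ref{average} it is isomorphic to
$W_P(\cB)$ in $\sD$.

Next, let $\cB$ be an $L^\vee(\cO)$--equivariant perverse sheaf. Then
$W_P(\cB)\in\sH_B$, and $FW_P(\cB)=F^L\cB$ has two natural actions of
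$B_k$. One comes from Theorem \ref{borel}; the other is inflated from
the action of $L_k$. We claim that they agree. Suppose first that
$\cB=\CT_\theta\Sat(V)$. Then (\ref{levi}) presents $W_P(\cB)$ as a
subquotient of $\Sat(V)$ in $\sH_B$. The corresponding subquotient of
the $B_k$--module $V$ is the sum of the weight spaces with weights in
$\theta$, so the claim holds. By Lemma \ref{parabolic}(c), every $\cB$
is a subquotient of a sum of such sheaves. Since $W_P$ is exact, the
claim follows by naturality.

By Lemma \ref{parabolic}(a), the objects $\cA\in\sD$ with all $FH^i\cA$
in $\Rep(P_k)$ form a triangulated subcategory. By the claim and Lemma
\ref{parabolic}(b), this subcategory is $\sD'=\sD_P$. Hence the
t--structure restricts to $\sD_P$, and Theorem \ref{borel} identifies
its heart $\sH_P$ with $\Rep(P_k)\subset\Rep(B_k)$. By Proposition
\ref{tensor}, $\sH_P$ is stable under $\star$ and the equivalence is a
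tensor functor. \qed

\section{The multiplicity formula}

\subsection{The varieties $M_{\l,\mu}$}\label{varieties}
For $\l,\mu\in X$, Ion's variety is
$$
M_{\l,\mu}=\big(U(\cK)x^{-\mu}I\cap Kx^{-\l}I\big)/I
\subset G^\vee(\cK)/I.
$$
We compare it with $Y_{\l,\mu}=S_\mu\cap O_\l\subset\Gr$. Let
$\ell(w_\circ)$ be the number of positive roots, and put
$$
n_{\l,\mu}=\<\l_+-\mu,\rho\>+\ell(w_\circ)-c_\l,\qquad
y_{\l,\mu}=\<\l_++\mu,\rho\>-c_\l.
$$

\begin{Lm}\label{correspondence}
There is a variety which is an affine space bundle over both
$M_{\l,\mu}$ and $Y_{\l,\mu}$. The fiber dimension over $Y_{\l,\mu}$
minus that over $M_{\l,\mu}$ is $n_{\l,\mu}-y_{\l,\mu}$.
\end{Lm}
\begin{proof}
Let $\Omega=\{u\in U(\cK)\ |\ x^\mu u\in Ix^\l K\}$ and
$U^\mu=x^{-\mu}U(\cO)_1x^\mu$. The maps $u\mapsto x^\mu uK$ and
$u\mapsto u^{-1}x^{-\mu}I$ identify $Y_{\l,\mu}$ with $\Omega/U(\cO)$
and $M_{\l,\mu}$ with $U^\mu\backslash\Omega$. For $\xi\ll0$ the group
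$U'=x^\xi U(\cO)x^{-\xi}$ contains $\Omega$, $U(\cO)$ and $U^\mu$.
Choose a congruence subgroup $U''$, normal in $U'$, which lies in
$U(\cO)\cap U^\mu$. Then $\Omega/U''$ is a principal bundle over the two
varieties, for the unipotent groups $U(\cO)/U''$ and $U^\mu/U''$
respectively. Their dimensions differ by
$\sum_{\a>0}(1-\<\mu,\a^\vee\>)=n_{\l,\mu}-y_{\l,\mu}$.
\end{proof}

Consequently the irreducible components of the two varieties
correspond, and
\begin{equation}\label{same}
H_c^{2n_{\l,\mu}-i}(M_{\l,\mu},k)\cong
H_c^{2y_{\l,\mu}-i}(Y_{\l,\mu},k),
\end{equation}
compatibly with the bases in degree $i=0$.

\begin{Lm}\label{transverse}
Let $Z=S_\mu\cap\Gr_\l$. The variety $Y_{\l,\mu}=Z\cap O_\l$ is empty or
of pure dimension $y_{\l,\mu}$. There is a smooth dense open subset
$Z^\circ\subset Z$, transverse to $O_\l$ in $\Gr_\l$, such that
$Z^\circ\cap O_\l$ is dense in $Y_{\l,\mu}$. Each connected component of
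$Z^\circ$ meets $O_\l$ in an irreducible or empty set.
\end{Lm}
\begin{proof}
Recall that $O_\l=p^{-1}(C^-)$, where $C^-=\oU x^\l$. Let $C$ be a
$U$--orbit in $G^\vee x^\l$. The intersection $C\cap C^-$ is transverse.
It is irreducible or empty, being isomorphic to an open subset of a
Richardson variety in the full flag variety \cite{richardson}. A
subgroup of $U$ acts simply transitively on $C$. So a $U$--stable
subvariety $Z'\subset p^{-1}(C)$ is a product $C\times Z'_0$, and
$Z'\cap O_\l=(C\cap C^-)\times Z_0'$. In particular,
\begin{equation}\label{estimate}
\dim(Z'\cap O_\l)\le\dim Z'-c_\l
\end{equation}
for every $U$--stable subvariety $Z'$ of $\Gr_\l$.

The variety $Z$ is $U$--stable and of pure dimension
$y_{\l,\mu}+c_\l$. Choose a smooth dense open $U$--stable subset
$Z^\circ$, each connected component of which lies over a single orbit
$C$. The product description gives transversality and irreducibility.
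By (\ref{estimate}), the set $(Z\setminus Z^\circ)\cap O_\l$ has
dimension less than $y_{\l,\mu}$. On the other hand, every component of
$Z\cap O_\l$ has dimension at least $y_{\l,\mu}$, because $O_\l$ is
smooth of codimension $c_\l$ in the smooth variety $\Gr_\l$. This gives
purity and density.
\end{proof}

\subsection{Proof of Theorem \ref{thm1}}
Purity follows from Lemmas \ref{correspondence} and \ref{transverse}.
Consider the complex
$$
\Delta_\l=j_{\l!}k[d_\l-2c_\l]\in\sD_B.
$$
By base change,
$$
F_\mu H^{-i}\Delta_\l=H_c^{2y_{\l,\mu}-i}(Y_{\l,\mu},k).
$$
Together with (\ref{same}) and Theorem \ref{borel}, this defines the
action of $B_k$ for every $i$. It remains to identify the module
$E_\l=FH^0\Delta_\l$.

The Gysin map of $O_\l\subset\Gr_\l$ gives morphisms
$\Delta_\l\to j_!k[d_\l]\to\cJ_\l$, and hence a $B_k$--linear map
$\gamma:E_\l\to V_\l$. By Theorem \ref{mvthm}(b), in weight $\mu$ it is
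a map between the top compactly supported cohomology groups of
$Y_{\l,\mu}$ and $Z$. These groups do not change if we pass to the dense
open subsets $Z^\circ\cap O_\l$ and $Z^\circ$. By transversality,
$\gamma$ then becomes the Gysin map of the submanifold
$Z^\circ\cap O_\l\subset Z^\circ$. So it sends the basis element of a
component of $Y_{\l,\mu}$ to the basis element of the component of $Z$
containing it. By Lemma \ref{transverse}, distinct components give
distinct basis elements.

Thus $\gamma$ is injective and maps our basis to a subset of the
Mirkovi\'c--Vilonen basis. Since $x^\l\in Y_{\l,\l}$, the image of
$\gamma$ contains $v_\l$, and therefore $D_\l$. In particular,
$E_\l=V_\l$ if $\l$ is antidominant.

We finish by showing that $E_\l$ is generated by its $\l$--weight
space. Choose $\xi$ such that $\xi$ and $\l+\xi$ are antidominant. The
affine space
$$
O'=x^{-\xi}O_{\l+\xi}=\big(x^{-\xi}\oU(\cO)x^\xi\big)x^\l
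$$
contains $O_\l^-$ as a closed subvariety. Write $k_A$ for the constant
sheaf on a subvariety $A\subset\Gr$, extended by zero. Restriction to
$O_\l^-$ and the Gysin map of $O_\l^-\subset O_\l$ give morphisms in
$\sM$
$$
\Delta_{\l+\xi}\<-\xi\>=k_{O'}[-2\<\l,\rho\>]\longrightarrow
k_{O_\l^-}[-2\<\l,\rho\>]\longrightarrow\Delta_\l.
$$
The shifts match by the dimension formula in (\ref{product}). The
second morphism is an $F$--isomorphism, because
$S_\mu\cap O_\l=U_\l\times(S_\mu\cap O_\l^-)$ and $U_\l$ is an affine
space. On $F_\mu H^0$ the first morphism is the restriction map
$$
H_c^{2\<\mu-\l,\rho\>}(S_\mu\cap O',k)\to
H_c^{2\<\mu-\l,\rho\>}(S_\mu\cap O_\l^-,k).
$$
It is surjective, since $S_\mu\cap O'\cong Y_{\l+\xi,\mu+\xi}$ has
dimension at most $\<\mu-\l,\rho\>$. Hence $E_\l$ is a quotient of the
$B_k$--module $E_{\l+\xi}\otimes k_{-\xi}=V_{\l+\xi}\otimes k_{-\xi}$,
which is generated by a vector of weight $\l$. We conclude that
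$\gamma(E_\l)=D_\l$. \qed

The proof also tells us which basis elements occur.

\begin{Cor}
The submodule $D_\l\subset V_\l$ is spanned by the basis elements
attached to those components of the varieties $S_\mu\cap\Gr_\l$ which
meet $O_\l$. Over any field, the multiplicity of $\mu$ in $D_\l$ is the
number of irreducible components of $M_{\l,\mu}$.
\end{Cor}

\subsection{Final remarks}
The action of $B_k$ is not special to Iwahori orbits. By Proposition
\ref{quotient} and Theorem \ref{borel}, it exists on
$\bigoplus_\mu H_c^{i+2\<\mu,\rho\>}(S_\mu,\cA)$ for every
$T^\vee$--equivariant complex $\cA$ and every $i$. For example, if $Y$
is any $T^\vee$--stable locally closed subvariety of $\Gr$, then
$\bigoplus_\mu H_c^{i+2\<\mu,\rho\>}(Y\cap S_\mu,k)$ is a
$B_k$--module.

Theorem \ref{thm2} does not extend to an equivalence between $\sD_B$ and
$D^b\Rep(B_k)$, as is also pointed out in \cite[\S1.4]{adr}. Take
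$G=SL_2$ and $k=\C$, and let $\omega$ be the fundamental weight. Then
$\Gr_\omega=\mathbb P^1$, the orbit $O_\omega$ is a point, and
$W_{-\omega}(k)\cong j_{-\omega*}k[1]$. It follows that
$\Hom(W_{-\omega}(k),W_\omega(k)[2])=k$, while ${\rm Ext}^2$ vanishes in
$\Rep(B_\C)$. We have not described the whole category $\sD_B$ in terms
of $G_k$, and we have not identified the modules of Theorem \ref{thm1}
for $i>0$.

\end{document}
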